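\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemA}{Lemma}
\renewcommand{\thelemA}{\Alph{lemA}}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a word hyperbolic group. We show:
\begin{enumerate}
\item The Fourier algebra $A(\Gamma)$ has an approximate unit of multiplier norm at most $1$.
\item The reduced $C^*$-algebra $C_r^*(\Gamma)$ has Grothendieck's metric approximation property.
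\end{enumerate}
Thus Haagerup's theorem on free groups extends to all hyperbolic groups, including those with property (T). For cocompact lattices in $\Sp(q,1)$, $q\ge2$, the completely bounded versions of both statements are known to be false.
\end{abstract}

\title{Hyperbolic group C$^*$-algebras have the metric approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
A function $\phi$ on a discrete group $\Gamma$ multiplies the Fourier algebra $A(\Gamma)$ into itself exactly when $\lambda(x)\mapsto\phi(x)\lambda(x)$ extends to a bounded map $M_\phi$ on $C_r^*(\Gamma)$. The norm of $M_\phi$ is the multiplier norm $\|\phi\|_{MA}$, and its completely bounded norm is written $\|\phi\|_{M_0A}$ (see \cite{DCH}). The infimum of the $M_0A$-bounds of approximate units in $A(\Gamma)$ is the Cowling--Haagerup constant of $\Gamma$. A Banach space has the metric approximation property if its identity map is a pointwise limit of finite rank contractions.

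In 1979, Haagerup \cite{H79} proved that the reduced $C^*$-algebra of a free group has this property. He combined the rapid decay inequality with the positive definiteness of $e^{-t|x|}$. The first ingredient is available for all hyperbolic groups \cite{dlH}. The second has no analogue in an infinite group with property (T), and the general forms of his argument \cite{JV,BN} assume a conditionally negative length function. The metric approximation property also holds whenever the Cowling--Haagerup constant is $1$, for instance for lattices in $\SO(q,1)$ \cite{DCH} and for groups acting properly on finite dimensional CAT(0) cube complexes \cite{GH,Mz}.

In 1989, Cowling and Haagerup \cite{CH} found that the constant is $2q-1$ for lattices in $\Sp(q,1)$. In 2008, Ozawa \cite{O} proved that it is finite for every hyperbolic group; see also \cite{MS} and the survey \cite{V}. This gives the bounded approximation property, but by \cite{CH} no estimate of completely bounded norms can give the metric one in general. As far as we know, the question has remained open for hyperbolic groups, and no infinite group with property (T) was known to have a reduced $C^*$-algebra with the metric approximation property. The following theorem settles both points.

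\begin{thm1}\label{thm:1}
The Fourier algebra of a word hyperbolic group has an approximate unit consisting of finitely supported functions of multiplier norm at most $1$.
\end{thm1}

The main idea comes from Haagerup's paper \cite{H} on Lie groups of higher rank. There a ``failure of Fubini's theorem'' on an amenable subgroup is integrated against a logarithmically divergent weight, and the result is nevertheless bounded, because the Hilbert transform is. This forces multipliers to be small, and rules out approximate units. We use the same mechanism to force an \emph{error term} to be small. For a suitable distance $d$, the obstruction to positivity of the multiplier $e^{-td}$ is the difference between a sum along a geodesic and its two one-sided parts. The Hilbert transform gains a factor $1/\log(1/t)$ on this difference, in a weighted Hilbert--Schmidt norm. An entropy estimate shows that the passage to this norm costs only $\sqrt{\log(1/t)}$.

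Section~\ref{sec:2} contains the applications to operator algebras. The approximating maps can be chosen contractive on matrices of any prescribed size (Theorem~\ref{thm:matrix}), and $C_r^*(\Gamma)$ has the metric approximation property (Corollary~\ref{cor:map}). It follows that the lattice theorem of \cite{H} becomes false when the $M_0A$-norm is replaced by the $MA$-norm (Corollary~\ref{cor:lattice}).

The appendix supplies the distance $d$ and the entropy estimate. The construction of $d$ adapts the flow of Mineyev \cite{Mi} and the metric of Mineyev and Yu \cite{MY}.

\section{Proof of Theorem~\ref{thm:1}}

\subsection*{Notation}
Let $\Gamma$ be hyperbolic, with neutral element $o$ and an ordered finite symmetric generating set. We write $|x|$ for the word length, $B_j$ for the ball of radius $j$ about $o$, and
$$[x|y]_w=\tfrac12\bigl(|w^{-1}x|+|w^{-1}y|-|x^{-1}y|\bigr),\qquad [x|y]=[x|y]_o .$$
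Up to an additive constant, $[x|y]_w$ is the distance from $w$ to any geodesic joining $x$ and $y$.

The normal form of $x$ is the lexicographically first geodesic word representing it. Subwords of normal forms are normal forms. Let $x_j$ be the prefix of length $j$, with $x_j=x$ for $j\ge|x|$, and put
$$T_v=\{x: x_{|v|}=v\},\qquad Z_v=v^{-1}T_v .$$
The normal forms are a regular language \cite[Theorems 2.5.1 and 3.4.5]{E}, so there are only finitely many different sets $Z_v$.

The pointwise product of kernels is denoted by $\circ$, and $\|F\|_S$ is the Schur multiplier norm. It is the least value of $\sup\|\xi(x)\|\sup\|\eta(y)\|$ over Hilbert space factorizations $F(x,y)=\langle\xi(x),\eta(y)\rangle$ (cf.\ \cite[Section 3]{H}). It is a Banach algebra norm. Choosing an Auerbach basis for the span of the columns gives
\begin{equation}\label{e:rank}
\|F\|_S\le \operatorname{rank}(F)\,\sup|F| .
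\end{equation}

We use the rapid decay inequality \cite{dlH}: there are $C,\sigma$ such that
\begin{equation}\label{e:RD}
\|\lambda(f)\|\le C(1+j)^\sigma\|f\|_2\qquad\text{if } f \text{ is supported in } B_j .
\end{equation}
The positive constants $C,\epsilon$ may change from line to line. They may depend on the group, on the kernel $d$ below and on fixed auxiliary parameters, but never on the data $t,b,\xi$ of \eqref{e:goal}.

\subsection*{Reduction to almost positivity}
Let $d$ be a real, symmetric, left invariant kernel on $\Gamma$ which vanishes on the diagonal. Put $d(x)=d(o,x)$ and
$$(x|y)_w=\tfrac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr),\qquad (x|y)=(x|y)_o .$$
Directly from the definition,
\begin{equation}\label{e:base}
(x|y)=d(w)+(x|y)_w-(x|o)_w-(y|o)_w,\qquad (x|o)_w=d(w)-(x|w).
\end{equation}
We call $d$ \emph{admissible} if for every $c>0$ there are $C,\epsilon>0$ with the following properties.
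\begin{enumerate}
\item[(a)] $|x|-C\le d(x)\le C|x|$.
\item[(b)] If $[x|y]\le c$ and $[x'|y]\le c$, then $|(x|y)|\le C$ and $|(x|y)-(x'|y)|\le Ce^{-\epsilon[x|x']}$.
\item[(c)] If $[x|y]\le c$ on $A\times A'$, then on this set $(x|y)=\sum_{j\ge0}\Delta_j(x,y)$, where $\Delta_j$ has rank at most $C$ and $|\Delta_j|\le Ce^{-\epsilon j}$.
\end{enumerate}
Admissible kernels exist by Theorem~\ref{thm:kernel}. We shall prove:

\begin{thm}\label{thm:poisson}
If $d$ is admissible, then $\|e^{-td}\|_{MA(\Gamma)}\to1$ as $t\downarrow0$.
\end{thm}

Let $M_t$ be the multiplier with symbol $e^{-td}$. It is unital and hermitian, and it is bounded by \eqref{e:RD}. We realize $C_r^*(\Gamma)$ by right convolutions on $\ell^2(\Gamma)$. Its elements are then left invariant kernels $b(x,y)$, they commute with $\lambda(\Gamma)$, and $M_tb=e^{-td}\circ b$. It is enough to show that
\begin{equation}\label{e:goal}
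\langle M_t(b^*b)\xi,\xi\rangle\ge -o(1)\qquad(t\downarrow0),
\end{equation}
uniformly over $b\in\C[\Gamma]$ with $\|b\|\le1$ and finitely supported unit vectors $\xi$. Indeed, \eqref{e:goal} gives $-o(1)\le M_ta\le1+o(1)$ uniformly for $0\le a\le1$. So for any sequence $t_i\downarrow0$ the maps $M_{t_i}$ induce a unital positive map on $\ell^\infty(C_r^*(\Gamma))/c_0(C_r^*(\Gamma))$. Such a map has norm $1$ \cite{RD}, whence $\|M_{t_i}\|\to1$.

From now on $d$ is admissible. Part (2) of the first lemma is a form of strong hyperbolicity \cite{NS}.

\begin{lemA}\label{l:A}\mbox{}
\begin{enumerate}
\item For $i\le j\le|x|$ we have $j-i-C\le d(x_j)-d(x_i)\le C(j-i)$. If $m$ is the integer part of $[x|y]$, then $(x|y)=d(x_m)+O(1)$.
\item We have $(y|z)_w\ge\min\{(x|y)_w,(x|z)_w\}-C$. If $u\ge0$ and $(x|y)_w\ge s+u$, then
$$\bigl|\min\{(x|z)_w,s\}-\min\{(y|z)_w,s\}\bigr|\le Ce^{-\epsilon u}.$$
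\end{enumerate}
\end{lemA}

\begin{proof}
By (b), $d$ is additive along geodesics up to a bounded error, and $d(x)-d(x')$ is bounded when $|x^{-1}x'|$ is. Now (1) follows from (a), and from \eqref{e:base} with $w=x_m$.

In (2) we may take $w=o$. Let $i$ be the integer part of $\min\{[x|y],[x|z]\}$. Then $[y|z]\ge i-C$ and $y_i$ is at bounded distance from $x_i$, so the first inequality follows from (1). It implies the second one for bounded $u$. For large $u$ we may assume by symmetry that $(x|z)<s$. Let $v=x_m$, where $m$ is the integer part of $[x|z]$. By (1), $[x|y]_v\ge u/C-C$. Since $[x|z]_v$ and $[x|o]_v$ are bounded, so are $[y|z]_v$ and $[y|o]_v$. By \eqref{e:base},
$$(x|z)-(y|z)=\bigl((x|z)_v-(y|z)_v\bigr)-\bigl((x|o)_v-(y|o)_v\bigr),$$
and (b) applies to both brackets.
\end{proof}

In particular, $[x|y]-C\le(x|y)\le\min\{d(x),d(y)\}+C$.

\subsection*{Rectangles and Schur norms}
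As in \cite{O}, we sort pairs of points by the place where their geodesics separate. Choose $c_0$ such that $|x_i^{-1}y_i|\le c_0$ whenever $i\le[x|y]$. Given $(x,y)$, let $m\le\min\{|x|,|y|\}$ be maximal subject to $|x_i^{-1}y_i|\le c_0$ for all $i\le m$. Then $m=[x|y]+O(1)$, and $m$ is constant on the rectangle
$$P=A_P\times A'_P=\{(x',y'): x'_{m+1}=x_{m+1},\ y'_{m+1}=y_{m+1}\}.$$
These rectangles partition $\Gamma\times\Gamma$. Put $m_P=m$, $v_P=x_m$ and $r_P=d(v_P)$.

For a given $m$, each point belongs to boundedly many of the sets $A_P$, $A'_P$ with $m_P=m$. By Lemma~\ref{l:A}, the same holds for the rectangles \emph{of level} $j$, by which we mean those with $j\le r_P<j+1$. Taking direct sums of factorizations, we get
\begin{equation}\label{e:level}
\|F\|_S\le C\sup_P\|F|_P\|_S\quad\text{if $F$ is supported on the rectangles of one level.}
\end{equation}

Let $\chi$ be the standard Gaussian distribution function, extended to an entire function, and put $\chi_z(x,y)=\chi((x|y)-z)$.

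\begin{lemA}\label{l:B}
There are maps $\zeta_r$, $r\in\R$, from $\Gamma$ to the unit ball of a real Hilbert space, such that the kernels $f_r(x,y)=\langle\zeta_r(x),\zeta_r(y)\rangle$ and $E_r=f_r-\chi_r$ satisfy:
\begin{enumerate}
\item $f_r(x,y)=0$ if $r>(x|y)+C$, and $\|\zeta_r(x)-\zeta_r(y)\|\le Ce^{-\epsilon((x|y)-r)}$.
\item $\|E_r|_P\|_S\le Ce^{-\epsilon|r-r_P|}$.
\item For all $l\ge1$, the kernel $E_r(x,y)-E_r(x_{m_P+l},y_{m_P+l})$ has Schur norm at most $Ce^{-\epsilon l}$ on $P$.
\end{enumerate}
Moreover, $\|\chi_z\|_S$ is bounded on every horizontal strip.
\end{lemA}

\begin{proof}
For $r<0$ let $\zeta_r(x)=\delta_o$. For $r\ge0$ and a large constant $c_1$, define $a_r(x)\in\ell^2(\Gamma)$ by
$$a_r(x)(w)=\max\{c_1-(x|o)_w,0\}\,1_{\{|d(w)-r|\le c_1\}},$$
and put $\zeta_r(x)=a_r(x)/\max\{1,\|a_r(x)\|\}$. The support of $a_r(x)$ lies within bounded distance of the prefixes $x_i$ with $d(x_i)=r+O(1)$, so it has bounded size. If $r\le d(x)$, then $\zeta_r(x)$ is a unit vector.

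If $w$ is in the supports of both $a_r(x)$ and $a_r(y)$, then $(x|y)\ge r-C$ by \eqref{e:base}. For any $w$ with $|d(w)-r|\le c_1$, \eqref{e:base} gives $(x|y)_w\ge(x|y)-r-C$. Lemma~\ref{l:A}(2) with $s=c_1$ and $z=o$ then bounds $a_r(x)(w)-a_r(y)(w)$. This proves (1).

Fix $P$, and let $F(x,y)=(x|y)-r_P$ on $P$. By \eqref{e:base} with $w=v_P$, the kernel $F$ has an expansion as in (c). Hence $\|F\|_S\le c_2$ for some constant $c_2$, by \eqref{e:rank}. Taylor's formula and Cauchy's estimates give
$$\|\chi(F+u)-\alpha\|_S\le2\sup_{|u'-u|\le2c_2}|\chi(u')-\alpha|,\qquad u,\alpha\in\C.$$
So for $z$ in a fixed strip, $r=\Re z$ and $\alpha=1_{\{r<r_P\}}$, we have $\|\chi_z|_P-\alpha\|_S\le Ce^{-|r-r_P|}$.

The kernel $f_r|_P$ vanishes for $r>r_P+C$. For the other $r$ it has bounded rank, since the vectors $\zeta_r(x)$, $x\in A_P$, are supported near a single prefix of $v_P$. By (1) and \eqref{e:rank}, $\|f_r|_P-\alpha\|_S\le Ce^{-\epsilon|r-r_P|}$. This proves (2), even for $f_r-\chi_z$ in place of $E_r$. Summing over the levels with \eqref{e:level}, and using $\|f_r\|_S\le1$, gives the last assertion.

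For (3), let $F'(x,y)=F(x_{m_P+l},y_{m_P+l})$. By (b) and \eqref{e:base}, $|F-F'|\le Ce^{-\epsilon l}$. By (c), $F-F'$ is within Schur distance $Ce^{-\epsilon l}$ of a kernel of rank at most $Cl$. Hence $\|F-F'\|_S\le Cle^{-\epsilon l}$ by \eqref{e:rank}. Taylor's formula gives the same bound for $\chi(F+u)-\chi(F'+u)$, uniformly in $u\in\R$. The corresponding difference for $f_r$ has bounded rank, and its entries are $O(e^{-\epsilon l})$ by (1).
\end{proof}

\subsection*{The defect}
Fix $t,b,\xi$ as in \eqref{e:goal}, with $t$ small. All terms $o(1)$ below are uniform in $b$ and $\xi$. Put
$$n=\lceil t^{-1/4}\rceil,\qquad \eta(y)=e^{-td(y)}\xi(y),\qquad g(r)=2te^{2tr}.$$
By Lemma~\ref{l:A}(1), $\sum_{m\le|y|}te^{-2t(d(y)-d(y_m))}\le C$ for all $y$. Therefore
\begin{equation}\label{e:mass}
\sum_P te^{2tr_P}\bigl(\|1_{A_P}\eta\|^2+\|1_{A'_P}\eta\|^2\bigr)\le C .
\end{equation}

Let $k(s)=(s\log n)^{-1}$ for $n\le s\le n^2$, and $k(s)=0$ elsewhere. This is a probability density of total variation $O(1/n)$. The integrals $\int_a^{a'}\frac{\sin s}{s}\,ds$ are bounded, and the integrals $\int_a^{a'}\frac{\cos s}{s}\,ds$ are bounded below, uniformly in $0<a<a'$. Hence
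\begin{equation}\label{e:hilbert}
|\Im\widehat k|\le\frac{C}{\log n},\qquad -\frac{C}{\log n}\le\Re\widehat k\le1 .
\end{equation}
The first inequality is the boundedness of the truncated Hilbert transform.

Put $\Theta=k*\chi$ and $\Theta_r(x,y)=\Theta((x|y)-r)$. The function $\Theta$ is $1$-Lipschitz, and $0\le\Theta\le\chi$. Up to an error $O(e^{-n})$, it equals $0$ on $(-\infty,2n/3]$ and $1$ on $[2n^2,\infty)$. By Lemma~\ref{l:B}, $\|\Theta_r\|_S\le C$. Since $\Theta'=\chi*dk$, the kernels $\Theta'((x|y)-z)$ have Schur norm $O(1/n)$ on every horizontal strip. By Taylor's formula and Cauchy's estimates,
\begin{equation}\label{e:shift}
\bigl\|\Theta\bigl((x|y)-r+\gamma(x,y)\bigr)-\Theta_r(x,y)\bigr\|_S\le C/n\qquad\text{if }\|\gamma\|_S\le c,
\end{equation}
where $C$ depends on $c$.

Let $b^\sharp(y,y')=\sum_x|b(x,y)||b(x,y')|$. As $\|b\delta_o\|\le1$, the dual form of \eqref{e:RD}, followed by \eqref{e:RD} itself, shows that
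\begin{equation}\label{e:sharp}
b^\sharp(y,y')\,1_{\{|y^{-1}y'|\le j\}}\quad\text{has operator norm at most }C(1+j)^{2\sigma}.
\end{equation}
For a family $F=(F_r)$ of functions on $\Gamma^3$, write
$$Q(F)=\int_\R g(r)\sum_{x,y,y'}F_r(x,y,y')\,b(x,y)\eta(y)\,\overline{b(x,y')\eta(y')}\,dr .$$
Call $F$ \emph{negligible} if $|F_r(x,y,y')|\le C\min\{e^{-\epsilon n},e^{-\epsilon(r-(y|y'))}\}$. In that case $\int g|F_r|\,dr\le Ce^{-\epsilon n/2}e^{2t(y|y')}$, so
$$|Q(F)|\le Ce^{-\epsilon n/2}\sum_{y,y'}e^{-td(y,y')}b^\sharp(y,y')|\xi(y)\xi(y')|=o(1),$$
because the sum is bounded by a power of $n$, by \eqref{e:sharp}.

The \emph{defect} is the real number
$$\mathcal D=Q\Bigl(E_r(y,y')\bigl(1-\Theta_r(x,y)-\Theta_r(x,y')\bigr)\Bigr).$$
The factor $E_r(y,y')$ confines $r$ to the place where the geodesics from $o$ to $y$ and $y'$ separate. The second factor removes from the sum over $x$ its two one-sided parts, in which $x$ follows $y$ or follows $y'$ beyond that place.

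\begin{lemA}\label{l:C}
$e^{2t^2}\langle M_t(b^*b)\xi,\xi\rangle\ge-\mathcal D-o(1)$.
\end{lemA}

\begin{proof}
Since $\int g(r)\chi(s-r)\,dr=e^{2t^2}e^{2ts}$, the left side is
$$Q(\chi_r(y,y'))=Q(f_r(y,y'))-2\Re Q\bigl(E_r(y,y')\Theta_r(x,y)\bigr)-\mathcal D .$$

The family $\Theta_r(x,y)\bigl(E_r(y,y')-E_r(x,y')\bigr)$ is negligible. Indeed, if $(x|y)\le r+n/2$, the first factor is $O(e^{-n})$. Otherwise the second factor is $O(e^{-\epsilon n})$, by Lemma~\ref{l:B}(1) and Lemma~\ref{l:A}(2) with $s=r+n/4$. The decay in $r-(y|y')$ follows from Lemma~\ref{l:B}(2), from $\Theta\le\chi$, and from $\min\{(x|y),(x|y')\}\le(y|y')+C$.

Consider the vectors
$$X_r=(f_r\circ b)\eta,\qquad Y_r=(\chi_r\circ b)\eta,\qquad \widetilde Y_r=(\Theta_r\circ b)\eta=\int k(s)Y_{r+s}\,ds .$$
We have $|X_r(x)|\le\|\sum_yb(x,y)\eta(y)\zeta_r(y)\|$, so $Q(f_r(y,y'))\ge\int g\|X_r\|^2dr$. Thus
\begin{align*}
Q(\chi_r(y,y'))+\mathcal D+o(1)&\ge\int g(r)\bigl(\|X_r\|^2-2\Re\langle\widetilde Y_r,X_r-Y_r\rangle\bigr)\,dr\\
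&\ge\int g(r)\bigl(2\Re\langle\widetilde Y_r,Y_r\rangle-\|\widetilde Y_r\|^2\bigr)\,dr .
\end{align*}

Let $h(r)=g(r)^{1/2}Y_r$. Write $\chi_r=f_r-E_r$ and split $E_r$ into levels. Lemma~\ref{l:B} and \eqref{e:level} give
$$\|Y_r\|\le C\sum_{j\in\Z}e^{-\epsilon|j-r|}\|1_{\{d\ge j-C\}}\eta\| .$$
Since $\sum_jte^{2tj}\|1_{\{d\ge j-C\}}\eta\|^2\le C$, the norm of $h$ in $L^2(\R,\ell^2(\Gamma))$ is bounded. Moreover
$$g(r)^{1/2}\widetilde Y_r=\int k(s)e^{-ts}h(r+s)\,ds,$$
and omitting $e^{-ts}$ changes this by $O(tn^2)=o(1)$ in $L^2$. By Plancherel's theorem, it remains to note that
$$2\Re\widehat k-|\widehat k|^2=\Re\widehat k\,(2-\Re\widehat k)-(\Im\widehat k)^2\ge-C/\log n,$$
by \eqref{e:hilbert}.
\end{proof}

\subsection*{Estimating the defect}
For a real kernel $G$, put
$$J(G)=b^*b-b^*(G\circ b)-(G\circ b)^*b .$$
Let $J_w$ be this operator for $G(x,y)=\Theta((x|y)_w)$, that is,
$$J_w(y',y)=\sum_x\overline{b(x,y')}\,b(x,y)\bigl(1-\Theta((x|y)_w)-\Theta((x|y')_w)\bigr).$$
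Then $J_w=J_w^*=\lambda(w)J_o\lambda(w)^*$, $\|J_w\|\le C$, and $|J_w(y',y)|\le b^\sharp(y,y')$. The next lemma lets $w$ run along geodesics of length about $n^4$.

\begin{lemA}\label{l:D}
Fix $c>0$. Let $\vartheta\in\ell^2(\Gamma)$ be supported in $B_{n^5}$. For $n^3/2\le|w|\le3n^4$, let $\Omega_w\subseteq B_{3n^5}$ be a set such that $[w|y]\le c$ and $[y|y']_w\le c$ whenever $\vartheta(y)\ne0$ and $y'\in\Omega_w$. Then, for small $t$,
$$\sum_w\|1_{\Omega_w}J_w\vartheta\|^2\le\frac{Cn^4}{(\log n)^2}\|\vartheta\|^2 .$$
\end{lemA}

\begin{proof}
Assume $\|\vartheta\|=1$. Let $\vartheta(y)\ne0$ and $y'\in\Omega_w$, and put $\tau=d(w)$ and $\ell=2(y'|o)_w$. We have $(y|o)_w=\tau+O(1)\ge n^3/2-C$, while $(y|y')_w$ is bounded. By Lemma~\ref{l:A}(2), $\ell$ is bounded. Hence $(w|y')=\tau+O(1)$, and $w$ is at bounded distance from a prefix of $y'$. For fixed $y'$, the intervals $[d(w),d(w)+1]$ with $y'\in\Omega_w$ therefore have bounded overlap, and there are $O(n^4)$ of them.

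We claim that for all $x$, with errors $O(e^{-\epsilon n})$,
\begin{equation}\label{e:freeze}
\Theta((x|y)_w)\approx\Theta(\tau-(x|y')),\qquad \Theta((x|y')_w)\approx\Theta((x|y')-\tau+\ell).
\end{equation}
For the first formula, Lemma~\ref{l:A}(2) at $w$ with $s=2n^2$ allows us to replace $(x|y)_w$ by $(x|o)_w=\tau-(x|w)$. The same lemma at $o$ with $s=\tau-n/2$ then allows us to replace $(x|w)$ by $(x|y')$. For the second, \eqref{e:base} gives
$$(x|y')_w=(x|y')-\tau+(x|o)_w+\ell/2 .$$
If $(x|y')_w\ge n/2$, then $(x|o)_w\approx\ell/2$, by Lemma~\ref{l:A}(2) with $s=n/4$. Otherwise both arguments of $\Theta$ are at most $n/2+C$. This proves the claim.

By \eqref{e:sharp}, the errors in \eqref{e:freeze} contribute $o(1)$ to the sum of squares. The right sides do not depend on $y$. Put
$$U_{y'}(r)=\bigl((\chi_r\circ b)^*b\vartheta\bigr)(y').$$
Then $\sum_{y'}|U_{y'}(r)|^2\le C$ for every $r$. Since $1-\chi(u)=\chi(-u)$, the main term of $(J_w\vartheta)(y')$ is
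\begin{equation}\label{e:main}
\int k(s)\bigl(U_{y'}(\tau-s)-U_{y'}(\tau-\ell+s)\bigr)\,ds .
\end{equation}
Only arguments of size $O(n^4)$ occur, and we set $U_{y'}=0$ outside that range.

Let $\kappa(s)=k(s)-k(-s)$. For every $\tau'\in[\tau,\tau+1]$, the expression \eqref{e:main} differs from $(\kappa*U_{y'})(\tau')$ by at most $(\omega*|U_{y'}|)(\tau')$, where
$$\omega(s)=\sum_\pm\sup_{|a|\le C}|k(\pm s+a)-k(\pm s)|,\qquad \|\omega\|_1\le C/n .$$
Now square, integrate over $\tau'$, and sum over $w$ and $y'$. By Plancherel's theorem the result is at most
$$C\bigl(\|\widehat\kappa\|_\infty^2+\|\omega\|_1^2\bigr)\sum_{y'}\int|U_{y'}(r)|^2\,dr ,$$
and this is $O(n^4(\log n)^{-2})$ by \eqref{e:hilbert}.
\end{proof}

\begin{lemA}\label{l:E}
$\mathcal D=o(1)$.
\end{lemA}

\begin{proof}
We have
$$\mathcal D=\sum_P\int g(r)\sum_{(y,y')\in P}E_r(y,y')\,J(\Theta_r)(y',y)\,\eta(y)\overline{\eta(y')}\,dr .$$
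Fix $l\ge1$. Restrict the integral to $|r-r_P|\le l$, and replace $E_r(y,y')$ by $E_r(y_{m_P+l},y'_{m_P+l})$. By Lemma~\ref{l:B} and \eqref{e:mass}, this changes $\mathcal D$ by at most $Cle^{-\epsilon l}$, with constants independent of $l$. It suffices to show that the new expression is $o(1)$ for each $l$. In the rest of the proof, constants may depend on $l$.

\emph{Change of base point.} Let $\alpha(x)=(x|o)_{v_P}$. This is bounded on $A_P\cup A'_P$. Choose a much larger constant $c_3$, let $\alpha'=\alpha1_{\{|\alpha|\le c_3\}}$, and put $\gamma(x,y)=r-r_P+\alpha'(x)+\alpha'(y)$. Let $y\in A_P\cup A_P'$. If $|\alpha(x)|\le c_3$, then \eqref{e:base} gives
$$(x|y)_{v_P}=(x|y)-r+\gamma(x,y).$$
Otherwise both sides are bounded above, by Lemma~\ref{l:A}(2) and \eqref{e:base}, so $\Theta$ is $O(e^{-n})$ at both. We may therefore replace $J(\Theta_r)$ by $J_{v_P}$. The error is a negligible term plus $O(1/n)$, by \eqref{e:shift} and \eqref{e:mass}.

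Next we discard the pairs with $|y|<m_P+l$ or $|y'|<m_P+l$. A given point occurs in this way for boundedly many $P$. By the Cauchy--Schwarz inequality and \eqref{e:mass}, these pairs contribute $O(\sqrt t)$.

Define vectors $\xi_v$, finitely many of which are nonzero, by
$$\xi_v(z)=\sqrt t\,e^{td(v)}\eta(vz)1_{Z_v}(z).$$
As in \eqref{e:mass}, $\sum_v\|\xi_v\|^2\le C$. What remains of $P$ is a union of products $T_v\times T_{v'}$ with $|v|=|v'|=m_P+l$. Here $v=v_Pu$ and $v'=v_Pu'$, with $u,u'$ of bounded length. Such a product contributes
$$a_{v,v'}\langle\lambda(u')^*J_o\lambda(u)\xi_v,\xi_{v'}\rangle,\qquad |a_{v,v'}|\le C .$$
There are boundedly many possibilities for $(u,u',Z_v,Z_{v'})$. Fix one that occurs, say $(u,u',Z,Z')$. Then $[y|y']$ is bounded on $uZ\times u'Z'$, and the matrix $(a_{v,v'})$ has at most one nonzero entry in each row and column.

Let $\xi_v'=1_{B_{n^5}}\xi_v$. Then $\sum_v\|\xi_v-\xi'_v\|^2\le Ce^{-2tn^5}\le Ce^{-2n}$. Define operators $X$ and $S$ on $\ell^2(\Gamma)$ by
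$$X\delta_v=\xi'_v,\qquad S=1_{Z'\cap B_{2n^5}}\,\lambda(u')^*J_o\lambda(u)\,1_{Z\cap B_{2n^5}} .$$
It is now enough to prove that the trace norm $\|X^*SX\|_1$ is $o(1)$. We shall apply Theorem~\ref{thm:trace} to $\rho=XX^*$.

\emph{Almost invariance of $\rho$.} For $m\in\Gamma$ let $V_m=\lambda(m)^*1_{T_m}$, and put $\Phi_j(Y)=\sum_{|m|=j}V_mYV_m^*$. Then $\sum_{|m|=j}V_m^*V_m\le1$ and $\Phi_i\Phi_j=\Phi_{i+j}$. Moreover
$$V_m\xi_v=e^{-t(d(vm)-d(v))}\xi_{vm}\quad\text{if } m\in Z_v,$$
and $V_m\xi_v=0$ otherwise. Since $\sum_{|v|<j}\|\xi_v\|^2\le Ctj$, it follows that $\|\Phi_j\rho-\rho\|_1\le C(tj+e^{-n})$. Hence
$$\Psi=n^{-3}\sum_{n^3\le j<2n^3}\Phi_j\qquad\text{satisfies}\qquad\|\Psi\rho-\rho\|_1\le C/n .$$

Write $\sum_{i=1}^{n-1}\Psi^i=\sum_jp_j\Phi_j$, where $n^3\le j\le2n^4$. A random walk with steps uniform in $[n^3,2n^3)$ visits any $n^3$ consecutive integers at most once. Conditioning on the last step gives $p_j\le n^{-3}$. The operator $W=\frac1n\sum_{i=0}^{n-1}(\Psi^*)^i(\rho)$ therefore satisfies
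\begin{equation}\label{e:W}
\Tr(WS^*S)\le\frac Cn+\frac1{n^4}\sum_v\ \sum_{n^3\le|m|\le2n^4}\|SV_m^*\xi'_v\|^2 .
\end{equation}

\emph{The norms of $S$.} If $m\notin Z$, then $1_ZV_m^*=0$. If $m\in Z$, then $1_ZV_m^*=\lambda(m)1_{Z''}$, where $Z''$ depends on $m$ and belongs to the finite family $\{Z_v\}$. Consider the $m$ with a given $Z''$, and put $w=(um)^{-1}$. Then
$$\|SV_m^*\xi'_v\|=\|1_{\Omega_w}J_w1_{Z''}\xi'_v\|,\qquad\Omega_w=wu'(Z'\cap B_{2n^5}).$$
For $y\in Z''$ we have $|my|=|m|+|y|$, so $[w|y]\le|u|$. Also $my\in Z$, so $[y|wu'z']_w=[umy|u'z']$ is bounded for $z'\in Z'$. Thus Lemma~\ref{l:D} applies to $\vartheta=1_{Z''}\xi'_v$, and \eqref{e:W} gives
$$\Tr(WS^*S)\le C(\log n)^{-2}.$$
The same bound holds for $\Tr(WSS^*)$, because $S^*$ has the same form as $S$.

Finally, for a given $x$ there are at most $C(1+|x|)$ pairs $(y,y')\in uZ\times u'Z'$ with $y^{-1}y'=x$, since $y^{-1}$ must lie near a geodesic from $o$ to $x$. By \eqref{e:sharp}, the Hilbert--Schmidt norm of $S$ satisfies $\|S\|_2^2\le n^{c_4}$ for some constant $c_4$. Theorem~\ref{thm:trace} with $\Lambda=n^{c_4+1}$ now yields
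$$\|X^*SX\|_1^2\le C\log n\,\bigl((\log n)^{-2}+n^{-1}\bigr)=o(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:poisson} and \ref{thm:1}]
Lemmas~\ref{l:C} and \ref{l:E} give \eqref{e:goal}, and hence Theorem~\ref{thm:poisson}. We finish by truncating, as in \cite{H79}. By \eqref{e:RD} and (a),
$$\|e^{-td}1_{\Gamma\setminus B_N}\|_{MA}\le C\sum_{j>N}(1+j)^\sigma e^{-tj},$$
which tends to $0$ as $N\to\infty$, for fixed $t$. So there are finitely supported functions which tend to $1$ pointwise and whose multiplier norms tend to $1$. Divide each by its norm. The resulting sequence is an approximate unit, because the finitely supported functions are dense in $A(\Gamma)$.
\end{proof}

\begin{rem*}
The bounds by powers of $n$ rest on \eqref{e:sharp}, which uses that $b$ has scalar coefficients. With matrix coefficients of unrestricted size there is no such bound for $\|S\|_2$. This is why the proof does not apply to the completely bounded norm.
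\end{rem*}

\section{Results about operator algebras and lattices}\label{sec:2}
Let $\id_p$ denote the identity map on the $p\times p$ matrices.

\begin{thm}\label{thm:matrix}
Let $\Gamma$ be a hyperbolic group. There are finitely supported functions $\phi_p$, $p\ge1$, such that $\phi_p\to1$ pointwise and $\|M_{\phi_p}\otimes\id_p\|\le1$.
\end{thm}

\begin{proof}
Let $F$ be a finite group with an irreducible representation of dimension $p$. The group $\Gamma\times F$ is hyperbolic. Generate it by $F$ and the generators of $\Gamma$. The projection onto $\Gamma$ then changes word distances by at most $1$, so an admissible kernel $d$ on $\Gamma$ pulls back to an admissible kernel on $\Gamma\times F$.

The algebra of $p\times p$ matrices over $C_r^*(\Gamma)$ is a direct summand of $C_r^*(\Gamma\times F)$. Theorem~\ref{thm:poisson} therefore gives $\|M_t\otimes\id_p\|\to1$ as $t\downarrow0$. Choose $t_p\le1/p$ such that this norm is at most $1+1/p$. Since $\|T\otimes\id_p\|\le p^2\|T\|$ for any bounded map $T$, we can truncate and normalize $e^{-t_pd}$ as in the proof of Theorem~\ref{thm:1}.
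\end{proof}

\begin{cor}\label{cor:map}
Let $\Gamma$ be a hyperbolic group. Then:
\begin{enumerate}
\item $C_r^*(\Gamma)$ and $A(\Gamma)$ have the metric approximation property.
\item The identity of the group von Neumann algebra of $\Gamma$ is a pointwise $\sigma$-weak limit of normal finite rank contractions.
\end{enumerate}
\end{cor}

\begin{proof}
The functions of Theorem~\ref{thm:1} act as finite rank contractions on both spaces in (1). These contractions converge to the identity on the dense subspace of finitely supported elements, and hence everywhere. Transposing the maps on $A(\Gamma)$ gives (2).
\end{proof}

By \cite[Theorem 2.3]{H}, a second countable locally compact group and a lattice in it admit approximate units with the same $M_0A$-bounds. The corresponding statement for $MA$-bounds fails.

\begin{cor}\label{cor:lattice}
Let $\Gamma$ be a cocompact lattice in $G=\Sp(q,1)$, $q\ge2$. Then:
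\begin{enumerate}
\item $A(\Gamma)$ has an approximate unit with $MA$-bound $1$, whereas every approximate unit of $A(G)$ has $MA$-bound at least $2q-1$.
\item $C_r^*(\Gamma)$ has the metric approximation property, but not the completely contractive approximation property.
\end{enumerate}
\end{cor}

\begin{proof}
The group $\Gamma$ is hyperbolic, which gives the positive statements. The negative ones are known, and we recall why. By \cite{CH}, a net in $A(G)$ that tends to $1$ uniformly on compact sets has $M_0A$-bound at least $2q-1$. Averaging on both sides over a maximal compact subgroup does not increase the $MA$-norm, and the two multiplier norms agree on biinvariant functions \cite[Proposition 1.6]{CH}. This gives (1). By \cite[Theorems 2.3 and 2.6]{H}, the bound $2q-1$ also applies to completely bounded finite rank approximations of the identity of $C_r^*(\Gamma)$. This gives (2).
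\end{proof}

\section{Appendix: On admissible kernels and a trace inequality}
The metric of \cite{MY} has exponential regularity of the kind required in (a) and (b). For the Schur estimates we also need the rank condition (c), so we give a complete construction, based on a variant of the flow in \cite{Mi}.

\begin{thm}\label{thm:kernel}
Every hyperbolic group carries an admissible kernel.
\end{thm}

\begin{proof}
Choose an integer $\delta\ge1$ such that $[x|z]_w\ge\min\{[x|y]_w,[y|z]_w\}-\delta$ for all points, and put $D=20\delta$.

\emph{A Markov chain.} Fix a target $m\in\Gamma$. The chain stops at $z$ if $|m^{-1}z|\le D$. Otherwise, let $h$ be the largest multiple of $D$ strictly below $|m^{-1}z|$. The chain then jumps to a uniformly chosen point of
$$N_m(z)=\{z':|m^{-1}z'|=h,\ [z|z']_m\ge h-\delta\}.$$
This set is nonempty and lies within distance $D+2\delta$ of $z$. By induction, every point $z$ visited by the chain started at $x$ satisfies
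\begin{equation}\label{e:track}
[x|z]_m\ge|m^{-1}z|-2\delta .
\end{equation}
Let $\theta_m^x$ be the law of the final position.

Suppose that $h$ is a multiple of $D$ with $2D\le h\le[x|x']_m$. The chains started at $x$ and $x'$ visit the sphere of radius $h$ about $m$, at points $z,z'$ with $[z|z']_m\ge h-4\delta$. The point at distance $h-D$ from $m$ on a geodesic to $z$ belongs to $N_m(z)\cap N_m(z')$. So independent chains meet at the next step with probability bounded below. Coupling them once they meet, we obtain
\begin{equation}\label{e:couple}
\|\theta_m^x-\theta_m^{x'}\|_1\le Ce^{-\epsilon[x|x']_m}.
\end{equation}

\emph{The kernel.} Put
$$\beta_m(x,y)=(\theta_m^x\otimes\theta_m^y)\{(z,z'):[z|z']_m\le2\delta\}.$$
The final position $z$ of the chain from $x$ either equals $x$ or satisfies $[x|z]_m\ge18\delta$. Hence $\beta_m(x,y)=1$ if $[x|y]_m=0$, and $\beta_m(x,y)=0$ if $[x|y]_m>4\delta$. It follows that
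$$d(x,y)=\sum_m\beta_m(x,y)-\sum_m\beta_m(o,o)$$
is symmetric and left invariant, vanishes on the diagonal, and satisfies (a). Up to an additive constant, which we may absorb in $\Delta_0$, we have $(x|y)=\sum_j\Delta_j(x,y)$, where
$$\Delta_j(x,y)=\frac12\sum_{|m|=j}\bigl(\beta_m(o,x)+\beta_m(o,y)-\beta_m(x,y)\bigr).$$

\emph{Condition} (b). Let $[x|y]\le c$. By thinness of triangles, only points $m$ within a fixed distance of $x_j$ or $y_j$ contribute to $\Delta_j$. If $j$ exceeds a constant $j_0$, no $m$ is close to both. Suppose that $m$ is close to $y_j$. Then $[x|m]\le c'$ for a constant $c'$, so $[o|x]_m\ge j-c'$. For $j>j_0$ with $j_0$ large, this gives $\beta_m(o,x)=0$, and $\beta_m(o,y)-\beta_m(x,y)=O(e^{-\epsilon j})$ by \eqref{e:couple}. By symmetry, $|\Delta_j|\le Ce^{-\epsilon j}$.

If also $[x'|y]\le c$, then \eqref{e:couple} gives in addition
$$|\Delta_j(x,y)-\Delta_j(x',y)|\le Ce^{-\epsilon([x|x']-j)}.$$
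Summing the smaller of the two bounds proves (b).

\emph{Condition} (c). Let $[x|y]\le c$ on $A\times A'$. We must bound the rank of $\sum_{|m|=j}\beta_m(x,y)$ on this set. Each $\beta_m$ has bounded rank, so we may assume that $j$ is large. By symmetry it suffices to treat the part of the sum in which $m$ is close to $y_j$. For fixed $y$, this part is a linear combination of functions $x\mapsto\theta_m^x(z)$ on $A$, where $|m|=j$ and $[x|m]\le c'$ for all $x\in A$. We show that these functions span a space of bounded dimension.

Let $h$ be the largest multiple of $D$ not exceeding $j-c'$. The chain from $x\in A$ to $m$ visits the sphere of radius $h$ about $m$, at a point $z^*$ say. By \eqref{e:track}, every point $z$ visited up to that time has $[o|z]_m\ge h-3\delta$, and so $[z|m]\le c'+D+3\delta$. In particular $|z^*|$ is bounded. Moreover, for every $z$ within distance $D+2\delta$ of such a visited point, a geodesic from $z$ to $m$ meets a fixed ball $B_{c''}$. Thus
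$$|m^{-1}z|-h=\min_{u\in B_{c''}}\bigl(|m^{-1}u|-h+|u^{-1}z|\bigr).$$
So the transitions leading to $z^*$ depend on $m$ only through the function $u\mapsto|m^{-1}u|-h$ on $B_{c''}$. There are boundedly many such functions. Let $\pi$ be the one belonging to $m$, and let $p_\pi(x,\cdot)$ be the law of $z^*$. The Markov property gives
$$\theta_m^x=\sum_{z^*}p_\pi(x,z^*)\,\theta_m^{z^*}.$$
The boundedly many functions $p_\pi(\cdot,z^*)$ therefore span a space containing all the functions in question.
\end{proof}

The last result is proved by telescoping an entropy, in the spirit of the entropy method for random walks \cite{KV}. The quadratic form that appears is the Bogoliubov--Kubo--Mori form.

\begin{thm}\label{thm:trace}
Let $V_1,\dots,V_N$ be operators on a Hilbert space with $\sum V_i^*V_i\le1$. Put $\Psi(Y)=\sum V_iYV_i^*$ and $\Psi^*(Y)=\sum V_i^*YV_i$. Let $X$ have finite rank, and suppose that $\rho=XX^*$ satisfies
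$$\Tr\rho\le K,\qquad\|\Psi\rho-\rho\|_1\le K/n .$$
Put $W=\frac1n\sum_{i=0}^{n-1}(\Psi^*)^i(\rho)$. Then for every Hilbert--Schmidt operator $S$ and every $\Lambda>0$,
$$\|X^*SX\|_1^2\le K\log(1+\Lambda K)\Bigl(\Tr\bigl(W(S^*S+SS^*)\bigr)+\frac2\Lambda\|S\|_2^2\Bigr).$$
\end{thm}

\begin{proof}
For an operator $A\ge1$, let
$$I(A)=\int_0^\infty\|X^*(A+s)^{-1}X\|_2^2\,ds .$$
This decreases when $A$ increases. Put $\rho'=\frac\Lambda n\rho$ and $A_j=1+\sum_{i<j}(\Psi^*)^i(\rho')$. Then
$$1=A_0\le A_1\le\dots\le A_n=1+\Lambda W\le1+\Lambda K .$$

The function $\log(1+x)$ is operator concave and vanishes at $0$. Jensen's operator inequality \cite{HP} therefore gives
$$\log(A_{j+1}-\rho')=\log\bigl(1+\Psi^*(A_j-1)\bigr)\ge\Psi^*(\log A_j).$$
For $A=A_{j+1}$ and $s\geq0$ we also have
$$(A-\rho'+s)^{-1}-(A+s)^{-1}\ge(A+s)^{-1}\rho'(A+s)^{-1},$$
and the left side integrates to $\log A-\log(A-\rho')$. Combining the two inequalities and pairing with $\rho$, we get
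$$\Tr(\rho\log A_{j+1})-\Tr(\Psi(\rho)\log A_j)\ge\frac\Lambda nI(A_{j+1})\ge\frac\Lambda nI(A_n).$$
Replacing $\Psi(\rho)$ by $\rho$ costs at most $\frac Kn\log(1+\Lambda K)$. Summing over $0\le j<n$ gives
\begin{equation}\label{e:entropy}
\Lambda\,I(A_n)\le2K\log(1+\Lambda K).
\end{equation}

Let $U$ be a contraction and $Y=XUX^*$. By H\"older's inequality,
$$\|(A_n+s)^{-1/2}Y(A_n+s)^{-1/2}\|_2\le\|(A_n+s)^{-1/2}X\|_4^2=\|X^*(A_n+s)^{-1}X\|_2 .$$
Since $A_n-1$ has finite rank, $A_n$ has an orthonormal eigenbasis, with eigenvalues $a_i$ say. In this basis,
$$\sum_{i,j}\frac{2|Y_{ij}|^2}{a_i+a_j}\le\sum_{i,j}\int_0^\infty\frac{|Y_{ij}|^2\,ds}{(a_i+s)(a_j+s)}\le I(A_n).$$
By the Cauchy--Schwarz inequality,
$$|\Tr(SY)|^2\le I(A_n)\sum_{i,j}\frac{a_i+a_j}2|S_{ji}|^2=I(A_n)\Bigl(\|S\|_2^2+\frac\Lambda2\Tr\bigl(W(S^*S+SS^*)\bigr)\Bigr).$$
Take the supremum over $U$ and use \eqref{e:entropy}.
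\end{proof}

\end{document}
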